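\documentclass[letterpaper,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Singularities of the MCF modeled on quadratic cones]{Analysis of mean curvature flow singularities modeled on area-minimizing quadratic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guo and Sesum proved that one of Vel\'azquez's symmetric solutions to the mean curvature flow has a smooth minimal hypersurface as its type II model, and they bounded its mean curvature between two different powers of the remaining time. We treat every smooth flow that has an area-minimizing quadratic cone of multiplicity one as a tangent flow, with no symmetry and no condition on the initial data. The type II model is always a Hardt--Simon leaf, and the mean curvature is bounded by an optimal power, at most $\frac12$, of the maximal curvature. The curvature blows up either at exactly one of Vel\'azquez's rates or faster than every power. At the first of these rates we find the exact asymptotics of the mean curvature, and at the others it is bounded. The superpolynomial case does not occur for closed symmetric flows, but it does occur in a ball. The examples also give local singularities with bounded mean curvature in $\R^4,\dots,\R^7$.
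\end{abstract}

\maketitle

\section{Introduction}

For integers $p,q\ge1$, put $m=p+q+1$ and consider the minimal cone
\[
\cC=\left\{(x',x'')\in\R^{p+1}\times\R^{q+1}\ \middle|\ q|x'|^2=p|x''|^2\right\}\subset\R^{m+1}.
\]
It is area-minimizing exactly when $m\ge8$, or $m=7$ and $p,q\ge2$. Its complement is then foliated by smooth minimal hypersurfaces, the Hardt--Simon leaves, and we set
\[
\alpha=\frac{2-m+\sqrt{m^2-8m+8}}{2}\in[-2,-1),\qquad \sigma=-\frac12+\frac{2}{1-\alpha}.
\]
For Simons' cone ($p=q\ge3$) and each integer $\ell\ge2$, Vel\'azquez \cite{V} found an $O(p+1)\times O(q+1)$ invariant mean curvature flow $\{\Sigma_t\}_{t_0\le t<0}$ whose tangent flow at the origin $O$ is $\cC$, and for which $(-t)^{-\ell/(1-\alpha)}\Sigma_t$ tends locally uniformly to a leaf. Guo and Sesum studied the case $\ell=2$.

\begin{thm}[\cite{GS}]\label{GS}
Let $p=q\ge4$ and $\ell=2$. For suitable initial data, $O$ is the only singular point of Vel\'azquez's solution, $(-t)^{-\frac12-\sigma}\Sigma_t$ converges locally smoothly to a leaf $\cM_k$, and $\sup|A_{\Sigma_t}|$ is comparable to $(-t)^{-\frac12-\sigma}$. For some $\varrho\in(0,1)$,
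\[
\limsup_{t\nearrow0}\,(-t)^{\frac12-\sigma}\sup|H_{\Sigma_t}|>0,\qquad
\limsup_{t\nearrow0}\,(-t)^{\frac12+(1-2\varrho)\sigma}\sup|H_{\Sigma_t}|<\infty.
\]
\end{thm}

Stolarski \cite{S1} later proved that $H$ is bounded when $\ell\ge4$ is even, and noted that $\ell\ge4$ might be necessary in $\R^8$. Liu \cite{L} removed the parity condition and constructed closed invariant solutions with the same two limits for every area-minimizing $\cC$ and every $\ell\ge2$. Huang \cite{Hu} extended the construction to certain cones without symmetry. All of these results concern specially prepared flows.

Less is known about an arbitrary singularity modeled on $\cC$. Fang and Han \cite{FH} proved that the tangent flow is unique. Stolarski \cite{S2} obtained a leaf as a blow-up limit assuming a bound on $H$. Park \cite{P} showed that such singularities are not generic and that one-sided ancient flows asymptotic to $\cC$ are static. Song and Stolarski \cite{SS} showed that the latter fails without one-sidedness.

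Two questions remain. What is the true rate of $H$ in Theorem \ref{GS}? And how much of that theorem is forced by the tangent flow alone? Our main result addresses both.

\begin{thm}\label{main}
Let $\cC$ be area-minimizing, and let $\{\Sigma_t\}_{t_0\le t<0}$ be a smooth mean curvature flow of properly embedded hypersurfaces in a ball about $O$. Suppose that one tangent flow at $(O,0)$ is $\cC$ with multiplicity one. Fix a small $r_0>0$, and let $\bA(t)$ and $\bH(t)$ be the suprema of $|A_{\Sigma_t}|$ and $|H_{\Sigma_t}|$ over $\Sigma_t\cap B_{r_0}$. Then $O$ is the only singular point in $B_{r_0}$ at time $0$, and the following hold as $t\nearrow0$.
\begin{enumerate}
\item There are a Hardt--Simon leaf $\cM$ and points $\xi(t)$ with $|\xi(t)|\le C|t|$ such that $\bA(t)\,(\Sigma_t-\xi(t))$ converges locally smoothly to $\cM$.
\item We have $\bH(t)\le C\,\bA(t)^{\frac{|\alpha|-1}{2}}$. In particular $\bH(t)\le C\sqrt{\bA(t)}$.
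\item The singularity has an order $\ell\in\{2,3,\dots\}\cup\{\infty\}$. If $\ell<\infty$, then $(-t)^{\frac{\ell}{1-\alpha}}\bA(t)$ has a finite positive limit. If $\ell=\infty$, then $(-t)^k\bA(t)\to\infty$ for every $k$.
\item If $3\le\ell<\infty$, then $\bH(t)$ is bounded. If $\ell=2$, then $(-t)^{-\frac12-\sigma}\Sigma_t$ converges locally smoothly to a leaf $\cM_a$, and
\[
\lim_{t\nearrow0}\,(-t)^{\frac12-\sigma}\,\bH(t)=\left(\tfrac12+\sigma\right)\max_{z\in\cM_a}|z\cdot\nu(z)|\in(0,\infty),
\]
where $\nu$ is the unit normal.
\end{enumerate}
\end{thm}

\begin{proof}
The order is defined by Theorem \ref{order}. The isolation of the singular point follows from \eqref{outer}. The rest is Proposition \ref{finite} for $\ell<\infty$ and Proposition \ref{infinite} for $\ell=\infty$.
\end{proof}

By \cite{V,L}, every finite order occurs for every area-minimizing $\cC$. The case $\ell=2$ shows that the exponent in (2) is optimal. For Simons' cone the profile curve of a leaf is convex, so $|z\cdot\nu|$ is largest at the tip. The solution in Theorem \ref{GS} therefore satisfies
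\[
\lim_{t\nearrow0}\,(-t)^{\frac12-\sigma}\sup_{\Sigma_t}|H_{\Sigma_t}|=\left(\tfrac12+\sigma\right)\dist(O,\cM_k).
\]
Statement (4) also covers the borderline case $\ell=3$ in $\R^8$.

The next two theorems concern infinite order.

\begin{thm}\label{closed}
In Theorem \ref{main}, suppose that $\Sigma_t$ is closed and $O(p+1)\times O(q+1)$ invariant. Then $\ell$ is finite. It is at most the number of intersections, counted with multiplicity, of the profile curves of $\cC$ and $\Sigma_{t_1}$, for any $t_1\in(t_0,0)$.
\end{thm}

\begin{thm}\label{example}
For all $p,q\ge1$ there is a smooth, properly embedded, $O(p+1)\times O(q+1)$ invariant mean curvature flow $\{\Sigma_t\}_{t_0\le t<0}$ in a ball about $O$ whose tangent flow at $(O,0)$ is $\cC$ with multiplicity one, and such that for some $c,C>0$
\[
c\,e^{1/|t|}\le\sup|A_{\Sigma_t}|\le C\,e^{1/|t|},\qquad \sup|H_{\Sigma_t}|\le e^{-c/|t|}.
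\]
\end{thm}

Thus $\ell=\infty$ cannot be removed from Theorem \ref{main}. Theorem \ref{example} does not require $\cC$ to be minimizing, so it applies in every $\R^{m+1}$ with $m\ge3$. For closed embedded flows, $H$ must blow up at the first singular time in $\R^3$ \cite{LW}, and this is expected up to $\R^7$. Our examples are not closed and do not refute that conjecture, but they disprove its local version. We do not know whether a closed flow without symmetry can have infinite order, or whether $H$ is always bounded when $\ell=\infty$.

To prove Theorem \ref{main} we restrict to the flow the function $F$ that labels the leaves. We show that $F$ is uniformly close to a solution of a linear heat equation on $\cC$, even in the tip region. Without symmetry, the part of this solution that fixes the size of the tip may be hidden under larger terms that move, rotate and bend the cone. We absorb these terms one at a time into an approximate flow with a conical point.

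Several ingredients have earlier sources. Trapping between leaves is used in the elliptic theory of Edelen and Spolaor \cite{ES}. Our conical flows are formal parabolic versions of the surfaces in \cite{CHS}. Lemma \ref{decay} follows the scheme of Allard and Almgren \cite{AA}. Quantization of type II rates for radial solutions of the supercritical heat equation is due to Matano \cite{Ma} and Mizoguchi \cite{Mi}, and the proof of Theorem \ref{closed} borrows their idea of counting intersections with special solutions.

Section \ref{minimal} collects facts about the leaves, and Section \ref{admissible} constructs the conical flows. Section \ref{determine} states the two key estimates and uses them to define $\ell$. Section \ref{blowup} derives the curvature bounds. The key estimates are proved in Sections \ref{C0} and \ref{velocity}, and Theorems \ref{closed} and \ref{example} in Section \ref{last}.

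\section{Minimal hypersurfaces tangent to the cone at infinity}\label{minimal}

Except in the proof of Theorem \ref{example}, $\cC$ is area-minimizing. Its link is $\Lambda\cong S^p\times S^q$. We write $r=|y|$, $\vec H=H\nu$ and $L=\Delta+|A|^2$. The scale-invariant $C^j$ norm of a graph function $u$ at a point is $\sum_{i\le j}r^{i-1}|\nabla^iu|$. We write $f\approx g$ if $f/g$ lies between positive constants. The exponent $\kappa\in(0,\frac12)$ depends only on $p,q$ and may be decreased finitely many times.

We use the following facts from \cite{HS}, which apply because $\cC$ is strictly minimizing (see also \cite{ES} and \cite[Section 2.1]{P}). Each side $\{\pm(p|x''|^2-q|x'|^2)>0\}$ contains a smooth invariant minimal hypersurface $\cM_{\pm1}$ that meets every ray in that side once and transversally. Outside a compact set it is the normal graph over $\cC$ of $\pm r^\alpha+O(r^{\alpha-\kappa})$, and this expansion may be differentiated.

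Put $\cM_0=\cC$ and $\cM_{\pm a}=a^{\frac1{1-\alpha}}\cM_{\pm1}$ for $a>0$. Define $F:\R^{m+1}\to\R$ by $F=a$ on $\cM_a$, and let $\nu$ point towards increasing $F$. For $a\ne0$ the leaf $\cM_a$ carries the positive Jacobi field
\[
P_a=\frac{y\cdot\nu}{(1-\alpha)a}=\frac1{|DF|}\approx r^\alpha.
\]
The function $F$ is homogeneous of degree $1-\alpha$. If $d$ is the signed distance to $\cC$, then
\begin{equation}\label{F}
|DF|\le Cr^{-\alpha},\qquad |F|\approx r^{-\alpha}|d|,\qquad F=r^{-\alpha}d\,\bigl(1+O((|d|/r)^\kappa)\bigr).
\end{equation}
In particular, $|F|\le\lambda^{1-\alpha}$ implies $|d|\le C\lambda$.

On $\cM_a$, $a\neq0$, let $\cD f=P_a^{-1}L(P_af)$. The first lemma supplies barriers for $\cD$.

\begin{lem}\label{radius}
There is a smooth function $\hat r\approx r$ on $\cM_a$ with $|\nabla^j\log\hat r|\le C_jr^{-j}$ for $j\ge1$ such that, for every $\delta>0$ and some $\varsigma\in(0,1)$,
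\[
\cD\hat r^{\delta}\ge c\,r^{\delta-2},\qquad \cD\hat r^{-\varsigma}\le-c\,r^{-\varsigma-2}.
\]
The constants do not depend on $a$.
\end{lem}

\begin{proof}
By scaling let $a=\pm1$. Put $m_*=m+2\alpha\ge3$. Let $s$ be arclength on the profile curve from its endpoint, and let $w(s)$ be $P_a^2$ times the area of the orbit. On invariant functions $\cD f=(wf')'/w$, and $w=c\,s^{m_*-1}(1+O(s^{-\kappa}))$ at infinity. Define $\hat r$ by
\[
(\log\hat r)'=\frac{m_*-2}{w}\int_0^s\frac{w}{r^2}=\frac1s+O(s^{-1-\kappa}).
\]
Then $\hat r\approx r$, the derivative bounds hold, and
\[
\cD\hat r^{b}=b\,\hat r^{b}\left((m_*-2)r^{-2}+b|\nabla\log\hat r|^2\right).
\]
Take $b=\delta$, and $b=-\varsigma$ with $\varsigma$ small.
\end{proof}

The next lemma is a Liouville theorem. Unlike the one in \cite{P}, it does not assume that the flow lies on one side of $\cC$.

\begin{lem}\label{Liouville}
Consider smooth properly embedded mean curvature flows in $B_{R_i}\times[-R_i^2,0]$, with $R_i\to\infty$, whose spacetime tracks converge locally in the Hausdorff sense to a set $\mathcal S$. If $F(y)\to a$ as $|y|\to\infty$, uniformly for $(y,t)\in\mathcal S$, then $F=a$ on $\mathcal S$.
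\end{lem}

\begin{proof}
Let $\cZ$ be the closure of the projection of $\mathcal S$ to $\R^{m+1}$. Suppose that $\phi$ is smooth, $\phi|_{\cZ}$ has a local minimum at $z$, and $D\phi(z)\ne0$. We claim that
\begin{equation}\label{MP}
\tr_{D\phi(z)^\perp}D^2\phi(z)\ge0.
\end{equation}
Add $|y-z|^4$ to $\phi$ and choose $(z_j,t_j)\in\mathcal S$ with $z_j\to z$. For $i$ large depending on $j$, minimize $\phi+(t-t_j)^2$ over the part of the $i$th flow in a small closed ball about $z$ with $t_j-1\le t\le t_j$. At the minimum points, $y\to z$ and $t-t_j\to0$. There $D\phi$ is normal to the hypersurface, and $(\partial_t-\Delta)(\phi+(t-t_j)^2)\le0$ reads $\tr_{D\phi^\perp}D^2\phi\ge2(t-t_j)$. This proves \eqref{MP}.

Suppose that $b=\inf_{\cZ}F<a$. The infimum is attained at some $z_0$. Choose $K>|z_0|$ with $F\ge\frac12(a+b)$ on $\cZ\cap\partial B_K$. For $b'<b$ close to $b$ and nonzero, the smooth leaf $\cM_{b'}$ lies strictly below $\cZ$, and
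\[
\dist(z_0,\cM_{b'})<\min\{1,\dist(\cZ\cap\partial B_K,\cM_{b'})\}.
\]
Both properties persist for the graph $\mathcal N$ of a very small positive multiple of $P_{b'}\hat r$ over $\cM_{b'}\cap B_{K+2}$. By Lemma \ref{radius}, $H_{\mathcal N}>0$.

Let $z\in\cZ\cap\overline B_K$ and $y\in\mathcal N$ minimize $|z-y|$. Then $z\in B_K$, and $\mathcal N+(z-y)$ touches $\cZ$ from below at $z$. The signed distance $\phi$ to this translate has $\tr_{D\phi^\perp}D^2\phi(z)=-H_{\mathcal N}(y)<0$, contradicting \eqref{MP}. So $F\ge a$ on $\cZ$. The same argument gives $F\le a$.
\end{proof}

\begin{rem}\label{topology}
We have $\cM_a\cong\R^{p+1}\times S^q$ for $a>0$ and $\cM_a\cong S^p\times\R^{q+1}$ for $a<0$. Suppose that a compact hypersurface with boundary $\Lambda$ is the union of a small perturbation of a large piece of $\cM_a$ and a graph over an annulus in $\cC$. Then the factor $S^p$ of its boundary is null-homologous in it if and only if $a>0$. Hence two such hypersurfaces joined by an isotopy, with boundaries graphical over $\Lambda$, have parameters of the same sign.
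\end{rem}

\section{Admissible backgrounds}\label{admissible}

Given a base time $t_*\le0$, let $Q_\rho=B_\rho\times\{t<0:|t-t_*|<\rho^2\}$. We always have $t_*=0$ or $\rho^2\le-t_*$. After translating and rescaling, $Q_1$ is therefore $B_1\times(-1,0)$ or $B_1\times(-1,1)$.

On $\cC$, the function $u=r^\alpha G$ solves $\partial_tu=Lu$ if and only if
\begin{equation}\label{heat}
\partial_tG=\cD G:=\partial_{rr}^2G+\frac{m_*-1}{r}\,\partial_rG+\frac1{r^2}\Delta_\Lambda G,\qquad m_*=m+2\alpha\ge3.
\end{equation}
A \emph{solution} on $Q_\rho$ is a bounded solution of \eqref{heat} on the part of $(\cC\setminus\{O\})\times\R$ in $Q_\rho$. We write $|G|_\rho$ for its supremum norm there. Functions on $\cC$ are extended to $\R^{m+1}$ by a choice of nearest point.

The eigenvalues of $-\Delta_\Lambda$ are
\[
\mu=(m-1)\left(\frac{i(i+p-1)}{p}+\frac{j(j+q-1)}{q}\right),\qquad i,j\ge0.
\]
An eigenfunction $\phi$ gives a Jacobi field $r^\gamma\phi$, whose \emph{exponent} $\gamma\ge\alpha$ solves $\gamma(\gamma+m-2)=\mu-(m-1)$. The exponents $\gamma\le1$ are as follows: $\alpha$, for constant $\phi$; $0$, for the translations $b\cdot\nu$; and $1$, for the rotations $Sy\cdot\nu$. Here $S$ is skew and orthogonal to $\mathfrak{so}(p+1)\oplus\mathfrak{so}(q+1)$. Fix $\delta\in(0,\frac12]$ such that all other exponents are at least $1+2\delta$.

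For smooth $c(t)$, the series
\begin{equation}\label{series}
\sum_{i\ge0}\frac{c^{(i)}(t)\,r^{\gamma+2i}}{4^i\,i!\,(\gamma+\frac m2)(\gamma+\frac m2+1)\cdots(\gamma+\frac m2+i-1)}\,\phi
\end{equation}
formally solves $\partial_tu=Lu$. When $c=(t_*-t)^j$, we call $r^{-\alpha}$ times this sum a \emph{mode}. It solves \eqref{heat} and is parabolically homogeneous of \emph{degree} $\gamma-\alpha+2j$. A \emph{polynomial} is a finite linear combination of modes.

The degrees form a discrete set, and each has finite multiplicity. The \emph{radial} modes $\pi_j$, with $\phi=1$, have degree $2j$ and satisfy $\pi_j(O,t)=(t_*-t)^j$. Non-radial modes are $O(r^{-\alpha})$ at the vertex. The only modes of degree $1-\alpha$ are the rotations.

\begin{lem}\label{Taylor}
Let $G$ be a solution on $Q_1$ and $M=\sup r|G|$. On $Q_{3/4}$, the function $G$, its Lipschitz constant and a H\"older norm of $\partial_tG$ are bounded by $CM$. For each $k>0$ there is a polynomial $T$, with all degrees less than $k$, such that
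\[
|T|_1\le C_kM,\qquad |G-T|_s\le C_kMs^k\quad\text{for }s\le\tfrac34.
\]
Consequently, a solution on $\{t<0\}$ with $|G|_s=O(s^k)$ as $s\to\infty$ is a polynomial of degree at most $k$.
\end{lem}

\begin{proof}
Let $\phi$ have exponent $\gamma$ and put $b=\gamma-\alpha$, so that $\mu=b(b+m_*-2)$. Then $g=r^{-b}\int_\Lambda G\phi$ solves the radial heat equation in dimension $m_*+2b$. Since $g=o(r^{2-m_*-2b})$, the axis is removable. After a cutoff near the parabolic boundary, $g$ is represented by the Bessel heat kernel. So $g$ is a smooth function of $(r^2,t)$ whose derivatives are bounded in the interior by multiples of $M$. Its Taylor polynomials give sums of modes.

Let $G^\perp$ be the part of $G$ with $b\ge k$. Then $r^{-k}\|G^\perp(r,\cdot,t)\|_{L^2(\Lambda)}$ is a subsolution of the radial heat equation in dimension $m_*+2k$, and the same representation bounds it by $C_kM$. Interior estimates away from the axis make this bound pointwise. This proves the expansion.

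Now expand about every point of the axis and use interior estimates again. The least positive degree is $-\alpha>1$, so the regularity statement follows. The last statement follows by applying the expansion on large cylinders.
\end{proof}

Fix an integer $J\ge6$. Let $\phi_j$ be a basis of the eigenfunctions with exponents $1<\gamma_j\le J$. A \emph{background} $\cB=(\xi,R,(c_j))$ consists of smooth functions of $t\in[-1,0]$ with values in $\R^{m+1}$, $SO(m+1)$ and $\R$. A family of backgrounds is \emph{bounded} if it is bounded in every $C^i$. Put $v=R^{-1}\xi'$ and $\Omega=R^{-1}R'$, and let $X$ denote the list of variables
\[
r^{2i+1}v^{(i)}(t),\qquad r^{2i+2}\Omega^{(i)}(t),\qquad r^{2i+\gamma_j-1}c_j^{(i)}(t)\qquad(i\ge0).
\]
The \emph{weight} of a monomial in $X$ is its power of $r$. Every variable has weight at least $2\delta$, and only finitely many monomials lie below a given weight.

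\begin{lem}\label{formal}
There is a polynomial $\mathcal P(X)$, with no constant term and with coefficients in $C^\infty(\Lambda)[\log r]$, such that for $w=r\mathcal P(X)$ the hypersurfaces
\[
\xi(t)+R(t)\{y+w(y,t)\nu(y):y\in\cC\setminus\{O\},\ |y|\text{ small}\}
\]
move by mean curvature up to an error $O(r^J)$. The same bound holds for all derivatives of the error by $r\nabla$ and $\partial_t$, uniformly over bounded families.
\end{lem}

\begin{proof}
The exact equation has the form
\begin{equation}\label{eqw}
Lw=\partial_tw+(v+\Omega y)\cdot\nu+r^{-1}\mathcal Q\left(\tfrac yr;\tfrac wr,\nabla w,r\nabla^2w,rv,r^2\Omega\right),
\end{equation}
where $\mathcal Q$ is smooth and vanishes to second order in its last five arguments. We solve it as a formal series in $X$.

For the linear part, add the series \eqref{series} with data $c_j\phi_j$, with $\gamma=0$ and $c'\phi=v\cdot\nu$, and with $\gamma=1$ and $c'r\phi=\Omega y\cdot\nu$. In the last two, omit the term $i=0$. This solves \eqref{eqw} without $\mathcal Q$.

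The nonlinear terms are found by induction on the weight. The terms of weight $e$ in $r\partial_tw$ and in the Taylor series of $\mathcal Q$ involve only terms of $w/r$ of smaller weight. So for each monomial of weight $e$ we must solve $L(r^{1+e}g)=r^{e-1}f$ with a given $f\in C^\infty(\Lambda)[\log r]$. By the Fredholm alternative on $\Lambda$, there is a solution $g\in C^\infty(\Lambda)[\log r]$; a resonance raises the power of $\log r$ by one. Finally, discard all terms of weight greater than $J+2$. Taylor's formula for $\mathcal Q$ gives the error bound.
\end{proof}

Apply a fixed linear extension operator from $\Lambda$ to the unit sphere to the coefficients of $w\nu$. This extends $w\nu$ to a vector field $E(y,t)$ with $|\partial_t^iD^jE|\le C_{ij}r^{1+\delta-j}$. Define
\[
\Psi_t(y)=\xi(t)+R(t)\,(y+E(y,t)),\qquad \Pi_t=\Psi_t^{-1}(\Sigma_t).
\]
Near $O$, the map $\Psi_t$ is a $C^1$ diffeomorphism and is smooth for $y\ne O$. Let $V$ be the normal velocity of $\Pi_t$. Then
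\begin{equation}\label{back}
H_{\Sigma_t}=(1+O(r^\delta))V+O(1),\qquad |A_{\Sigma_t}|=(1+O(r^\delta))|A_{\Pi_t}|+O(r^{\delta-1}).
\end{equation}
For $y\ne O$ the flow equation becomes
\begin{equation}\label{eqPi}
V=H_{\Pi_t}+\cR(y,t,\nu,A_{\Pi_t}).
\end{equation}
Here $\cR$ is affine in $A$. For bounded $rA$, the function $r\cR$ is $O(r^\delta)$, together with its derivatives by $rD_y$, $\partial_t$, $D_\nu$ and $D_{rA}$. By Lemma \ref{formal}, $\cR$ and $\partial_t\cR$ are $O(r^J)$ when evaluated on $\cC$. Therefore, on a graph over $\cC$ with small scale-invariant $C^2$ norm $\omega$,
\begin{equation}\label{R}
|\cR|+|\partial_t\cR|\le C\omega\,r^{\delta-1}+Cr^J.
\end{equation}
The same bound holds with $\omega=1$ wherever $|A|\le C/r$.

Let $T$ be a combination of non-radial modes of degree at most $J$. Then $r^\alpha T$ is a sum of series \eqref{series} with leading terms $b(t)\cdot\nu$, $S(t)y\cdot\nu$ and $\tilde c_j(t)r^{\gamma_j}\phi_j$. Define
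\[
\cB+T=\left(\xi+Rb,\ Re^{S},\ (c_j+\tilde c_j)\right).
\]
This change of background subtracts $T$ from $F$, in the following sense.

\begin{lem}\label{update}
Suppose that $\cB$ and $\cB+T$ lie in a bounded family and $|T|_\rho\le\eta=\eps\rho^{1-\alpha}$, with $\rho$ and $\eps$ small. Let $(\tilde y,t)\in Q_{\rho/2}$ and $(y,t)$ be the coordinates of one point with respect to $\cB+T$ and $\cB$. Then $|y-\tilde y|\le C\eps\rho$. If $|F(y)|\le\eta$, then
\[
|F(\tilde y)-F(y)+T(y,t)|\le C(\rho+\eps)^\kappa\eta.
\]
\end{lem}

\begin{proof}
At the times of $Q_\rho$ we have
\[
|b^{(i)}|\le C\eps\rho^{1-2i},\qquad|S^{(i)}|\le C\eps\rho^{-2i},\qquad|\tilde c_j^{(i)}|\le C\eps\rho^{1-\gamma_j-2i}.
\]
The new $v$ and $\Omega$ are $e^{-S}(v+\Omega b+b')$ and $e^{-S}(\Omega e^S+(e^S)')$. So on $Q_\rho$ the variables $X$ change by the corresponding variables of $(b',S',\tilde c_j)$, which are $O(\eps)$, plus $O(\eps(\rho+\eps))$. The nonlinear part of $\mathcal P$ has derivative $O(r^\delta)$, and $DE=O(r^\delta)$. Hence
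\[
y=\tilde y+W(\tilde y,t)+O\bigl(\eps\rho(\rho^\delta+\eps)\bigr),
\]
where $W$ is $b+S\tilde y$ plus the linear part of $E$ evaluated on $(b',S',\tilde c_j)$. By construction $|W|+\rho|DW|\le C\eps\rho$, and $W\cdot\nu=r^\alpha T$ on $\cC$.

Rescale so that the radius is $1$. If $r\le\eps^{1/6}$, then $|F(\tilde y)-F(y)|$ and $|T|$ are both at most $C\eps^{7/6}$. If $r\ge\eps^{1/6}$, then $|d|/r\le C\eps^{1/2}$ at both points, and
\[
d(y)=d(\tilde y)+r^\alpha T+O\bigl(\eps(\rho^\delta+\eps^{1/2})\bigr).
\]
Now apply \eqref{F}.
\end{proof}

\section{Determining the order of the singularity}\label{determine}

From now on $\{\Sigma_t\}$ is as in Theorem \ref{main}. We say that it is \emph{$\eps$-conical on $Q_\rho$} with respect to $\cB$ if, with $\eta=\eps\rho^{1-\alpha}$, at each time of $Q_\rho$ the set $\Pi_t\cap B_\rho$ lies in $\{|F|\le\eta\}$ and separates $\{F>\eta\}$ from $\{F<-\eta\}$ in $B_\rho$.

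For small $\eps$ the two separated sets are connected. So separation is inherited when the bound on $|F|$ is improved, when $\rho$ is reduced by a fixed factor, or when $\cB$ is changed as in Lemma \ref{update}. We therefore check it only once, in Lemma \ref{decay}.

For a function $f$ on the spacetime track $\Pi$ of $\Pi_t$, write
\[
\|f\|_\rho=\sup_{\Pi\cap Q_\rho}|f|,\qquad [f]_\rho=\sup_{\Pi\cap Q_\rho}\frac r\rho\,|f|.
\]
The two key estimates follow. They are proved in Sections \ref{C0} and \ref{velocity}.

\begin{prop}\label{key}
Fix $J$ and a bounded family of backgrounds. Suppose that the flow is $\eps$-conical on $Q_\rho$ with respect to one of them, that $\eps\ge\rho^J$, and that $\eps$, $\rho$, $|t_*|$, $|\xi(t_*)|$ are small. Let $o(1)$ denote quantities that tend to zero with these four numbers. Put $\eta=\eps\rho^{1-\alpha}$ and $\lambda=\eta^{\frac1{1-\alpha}}$.
\begin{enumerate}
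\item There is a constant $K$ such that in the \textbf{intermediate region} $Q_{7\rho/8}\cap\{r\ge K\lambda\}$, $\Pi_t$ is the normal graph over $\cC$ of a function $u$ with
\[
r^{2i+j}|\partial_t^i\nabla^ju|\le C_{ij}\,\eta\,r^\alpha.
\]
\item There is a solution $G$ on $Q_{3\rho/4}$ with $|G|\le C\eta$ and
\[
\|F-G\|_{\rho/2}\le o(1)\,\eta,\qquad[F-G]_{\rho/2}\le C(\rho+\eps)^\kappa\eta.
\]
\item Consider a sequence in which the four numbers tend to zero, and times $t$ of $Q_{\rho/2}$ with $G(O,t)/\eta\to a\ne0$. Then the rescaled \textbf{tip region} $\lambda^{-1}\Pi_t$ converges locally smoothly to $\cM_a$.
\end{enumerate}
\end{prop}

Along such a sequence, a subsequence of $\eta^{-1}G(\rho y,t_*+\rho^2t)$ converges uniformly on $Q_{1/2}$ to a solution $G_\infty$, by Lemma \ref{Taylor}. By (1), the hypersurfaces $\Pi_t\cap\overline B_{\rho/2}$ form an isotopy. So (3) and Remark \ref{topology} give
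\begin{equation}\label{sign}
G_\infty(O,\cdot)\text{ does not change sign.}
\end{equation}

\begin{prop}\label{speed}
In this situation, let $t_1$ be a time of $Q_{1/2}$ with $a=G_\infty(O,t_1)\ne0$. At time $t_*+\rho^2t_1$ we have $|V|\le C\eta\rho^{-2}r^\alpha$ in $B_{\rho/2}$, with $C$ uniform along the sequence. Moreover, locally uniformly on $\cM_a$,
\[
\frac{\rho^2}{\lambda}\,V(\lambda z)\longrightarrow\frac{\partial_tG_\infty(O,t_1)}{(1-\alpha)\,a}\ z\cdot\nu.
\]
\end{prop}

We record one consequence of Proposition \ref{key}. If $G'$ is any solution on $Q_{\rho/2}$ with $|G'|\le C\eta$, then
\begin{equation}\label{compare}
|G-G'|_{\rho/4}\le C[F-G']_{\rho/2}+C(\rho+\eps)^\kappa\eta.
\end{equation}
Indeed, the right side bounds $(r/\rho)|G-G'|$ on $Q_{\rho/3}$. This follows from (1) and (2) for $r\ge2K\lambda$ and is trivial for $r\le2K\lambda$. Then apply Lemma \ref{Taylor}.

In the rest of this section $t_*=0$. The tangent flow is unique by \cite{FH}, but we need a rate of convergence in terms of $F$, so we give a direct argument.

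\begin{lem}\label{decay}
With respect to the trivial background $(O,I,0)$, the flow is $C\rho^\kappa$-conical on $Q_\rho$ for all small $\rho$.
\end{lem}

\begin{proof}
Choose $\kappa$ so that no degree lies in $(1-\alpha,1-\alpha+\kappa]$. Let
\[
e(\rho)=\rho^{\alpha-1}\min_{R\in SO(m+1)}\ \sup_{\Sigma\cap Q_\rho}|F\circ R^{-1}|.
\]
Suppose that the rescalings by $1/\rho_i$ converge to a tangent flow. By the clearing-out lemma, the closures of their tracks converge locally in the Hausdorff sense, in $\{t\le0\}$, to the closure of its support. That set is invariant under parabolic dilations. Hence $e(s\rho)-e(\rho)\to0$ as $\rho\to0$, locally uniformly in $s>0$. By hypothesis $\liminf e=0$.

If $e(\rho_i)\to0$, the tangent flow is supported in a rotation of $\cC$. By the constancy theorem it is a multiple of that cone, and its Gaussian density forces multiplicity one. By Brakke's regularity theorem, a path joining the two sides then has odd intersection number with the rescaled hypersurfaces at time $-\frac12$. The same holds at all times by continuity. Thus separation holds whenever $\rho$ and $e(\rho)$ are small.

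\emph{Claim.} There is no sequence $\rho_i\to0$ such that $\rho_i\le\eps_i:=e(\rho_i)\to0$ and $e(s\rho_i)\le2\eps_i\max\{1,s^\kappa\}$ for $1/i\le s\le i$.

Suppose there is, and let $R_i$ be optimal at scale $\rho_i$. The optimal cones at scales $s\rho_i$ and $2s\rho_i$ are close to the same graph. So they differ by a rotation of size $C\eps_i\max\{1,s^\kappa\}$. Summing over dyadic scales, we get, for each $s$ and large $i$,
\[
\sup_{\Sigma\cap Q_{s\rho_i}}|F\circ R_i^{-1}|\le C\eps_i(s\rho_i)^{1-\alpha}(s^\kappa+|\log s|).
\]
Use the backgrounds $(O,R_i,0)$. By Proposition \ref{key}, the rescaled functions $F/(\eps_i\rho_i^{1-\alpha})$ subconverge, uniformly on each $Q_s$, to a solution $G$ with $|G|_s\le Cs^{1-\alpha}(s^\kappa+|\log s|)$. By Lemma \ref{Taylor} and the bound for large $s$, $G$ is a polynomial of degree at most $1-\alpha$. The bound for small $s$ excludes lower degrees. So $G$ is a rotation mode, and Lemma \ref{update} gives $e(\rho_i)=o(\eps_i)$. This contradiction proves the claim.

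If $\limsup e>0$, then by slow variation every small positive number is a limit value of $e$, and a diagonal sequence contradicts the claim. So $e\to0$. If $\rho^{-\kappa}e(\rho)$ is unbounded, choose $\rho_i$ at which $e(\rho)/(1/i+\rho^\kappa)$ is at least half its supremum over a fixed interval $(0,\rho_0]$. These suprema tend to infinity, so $\rho_i\to0$, and a subsequence contradicts the claim. Therefore $e(\rho)\le C\rho^\kappa$. Summing over dyadic scales, the optimal cones converge at the rate $\rho^\kappa$, and their limit is $\cC$.
\end{proof}

\begin{lem}\label{leading}
Let $\cB$ be a background with $\xi(0)=O$ and $R(0)=I$, and put
\[
k=\sup\{k_1:\|F\|_\rho=O(\rho^{k_1})\text{ as }\rho\to0\}.
\]
If $1-\alpha<k<J$, then there is a homogeneous polynomial $T\ne0$ of degree $k$ with $\|F-T\|_\rho=o(\rho^k)$.
\end{lem}

\begin{proof}
Apply Proposition \ref{key} at the scales $\rho_j=2^{-j}$ with $\eta=\rho_j^{k_1}$, where $k_1<k$ is close to $k$. The factor $(\rho+\eps)^\kappa$ gains a fixed power of $\rho_j$. So there is $k'\in(k,J)$, with no degree in $(k,k']$, such that the solutions $G_j$ satisfy
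\[
[F-G_j]_{\rho_j/2}\le C\rho_j^{k'},\qquad|G_{j+1}-G_j|_{\rho_j/8}\le C\rho_j^{k'}.
\]
The second bound is \eqref{compare}.

Choose $k''>k'$ with no degree in $(k,k'']$, and expand $G_{j+1}-G_j$ by Lemma \ref{Taylor}. The coefficients of its Taylor polynomial are $O(\rho_j^{k'-k})$, and its remainder on $Q_\rho$ is $O(\rho_j^{k'}(\rho/\rho_j)^{k''})$ for $\rho\le\rho_j/16$. Summing these geometric series gives a polynomial $T$ of degree at most $k$ with
\[
[F-T]_\rho\le C\rho^{k'}.
\]
By the definition of $k$, $T$ has no terms of degree less than $k$.

Now use Proposition \ref{key} with $\eta=\|F\|_\rho+\rho^{k'}$, and \eqref{compare} with $G'=0$. This gives
\[
\|F\|_{\rho/4}\le C[F]_{\rho/2}+o(1)\bigl(\|F\|_\rho+\rho^{k'}\bigr).
\]
By iteration, $\|F\|_\rho\le C\rho^k$. If $T=0$, the same iteration gives $\|F\|_\rho\le C\rho^{k'}$, contrary to the definition of $k$. Finally, take $\eta=C\rho^k$ and $G'=T$ to get $\|F-T\|_{\rho/4}=o(\rho^k)$.
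\end{proof}

\begin{thm}\label{order}
One of the following holds, for backgrounds with $\xi(0)=O$ and $R(0)=I$.
\begin{enumerate}
\item \textup{(Order $\ell<\infty$.)} There are $J$, a background, an integer $\ell$ with $4\le2\ell<J$, and a homogeneous polynomial $T$ of degree $2\ell$ such that
\[
\|F-T\|_\rho=o(\rho^{2\ell}),\qquad T(O,t)=a(-t)^\ell,\quad a\ne0.
\]
\item \textup{(Order $\infty$.)} For every $J$ there is a background with $\|F\|_\rho=O(\rho^k)$ for all $k<J$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $J$ and start with the trivial background. Its exponent $k$ exceeds $1-\alpha$ by Lemma \ref{decay}. If $k<J$, let $T$ be given by Lemma \ref{leading}. If $T$ contains a radial mode, then $k=2\ell>1-\alpha>2$, and (1) holds.

Otherwise replace $\cB$ by $\cB+T$. This does not change $\xi(0)$ or $R(0)$, since $k>1-\alpha$. By Lemma \ref{update}, now $\|F\|_\rho=o(\rho^k)$. By Lemma \ref{leading}, the new exponent is a strictly larger degree or is at least $J$. Only finitely many degrees lie below $J$, so the process ends.
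\end{proof}

The curvature rates found in the next section show that $\ell$ does not depend on any of these choices.

\section{Type II singularity and blow-up of the mean curvature}\label{blowup}

Suppose that Proposition \ref{key} applies with $\eta\le C\rho^4$. Since $\alpha\ge-2$, its first part and \eqref{back} show, for each fixed $\theta>0$ and small $\rho$, that
\begin{equation}\label{outer}
|A_{\Sigma_t}|\le\frac Cr,\qquad|H_{\Sigma_t}|\le C(\theta)\qquad\text{in }Q_{3\rho/4}\cap\{r\ge\theta\rho\}.
\end{equation}
By Theorem \ref{order}, this applies with $t_*=0$ at all small scales. So these bounds hold in the \textbf{outer region} $\frac1{10}\sqrt{-t}\le r\le2r_0$ if $r_0$ is small. In particular, the singular point is isolated.

\begin{prop}\label{finite}
Statements (1)--(4) of Theorem \ref{main} hold if $\ell<\infty$.
\end{prop}

\begin{proof}
Let $t\nearrow0$ and put $\mu=(-t)^{\frac\ell{1-\alpha}}$. Apply Propositions \ref{key} and \ref{speed} with $t_*=0$, $\rho=4\sqrt{-t}$, $\eta=C\rho^{2\ell}$ and $t_1=-\frac1{16}$. Then $G_\infty=T/C$. We obtain $\mu^{-1}\Pi_t\to\cM_a$ locally smoothly, $|A|\le C/r$ for $r\ge C\mu$, and
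\[
|V|\le C\,\frac{\mu}{-t}\left(\frac r\mu\right)^\alpha\ \text{ in }B_{2\sqrt{-t}},\qquad
\frac{-t}{\mu}\,V(\mu z)\to-\frac{\ell}{1-\alpha}\,z\cdot\nu.
\]
Since $R(t)\to I$ and $|\xi(t)|\le C|t|$, it follows that $\mu^{-1}(\Sigma_t-\xi(t))\to\cM_a$ and $\mu\bA(t)\to\max_{\cM_a}|A|$. This proves (1) and (3).

Note that $r\ge c\mu$ on $\Pi_t$. If $\ell\ge3$, then $\mu/(-t)$ is bounded because $1-\alpha\le3$. So $\bH$ is bounded, by \eqref{back} and \eqref{outer}.

If $\ell=2$, then $\mu/(-t)=(-t)^{\sigma-\frac12}\to\infty$. The translation $\xi(t)$ and the term $O(1)$ in \eqref{back} are then negligible, which proves (4). In this case $\mu/(-t)=\mu^{\frac{1+\alpha}2}$, so (2) holds, and its two sides are comparable.
\end{proof}

When $\ell=\infty$, the expansion at the singular time does not see the tip. We expand instead about each regular time. The property \eqref{sign} then plays the role of the inequality $|f'|^2\le Cf$ for a nonnegative function with bounded second derivative.

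\begin{prop}\label{infinite}
Statements (1)--(3) of Theorem \ref{main} hold if $\ell=\infty$.
\end{prop}

\begin{proof}
For large $k$, take $J>k$ and apply Proposition \ref{key}(1) with $\rho=4\sqrt{-t}$ and $\eta=\rho^k$. Where $r$ is a large multiple of $\lambda$, the hypersurface is $C^2$ close to $\cC$. So $\bA(t)\ge c\rho^{-k/(1-\alpha)}$, which proves (3).

Now let $J=6$, and let $\cB_0$ be a background with $\|F\|_\rho=o(\rho^5)$. Fix $4<k'<k''<4+\kappa$ with no degree in $(4,k'']$. Take a base time $t_*<0$ close to $0$. From here on, cylinders and modes are centered at $t_*$, and $o(1)$ refers to $t_*\to0$. We use the bounded family of backgrounds obtained from $\cB_0$ by successively adding polynomials of degree at most $4$ whose coefficients have total absolute sum at most $1$.

\emph{Step 1: iteration.} Put $\rho_j=\theta^j\sqrt{-t_*}$, with $\theta$ small. We construct backgrounds $\cB_j$ and radial polynomials $\pi=a_0+a_1\pi_1+a_2\pi_2$, depending on $j$, such that for $\rho=\rho_j$
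\begin{equation}\label{ind}
[F-\pi]_\rho\le\rho^{k'},\qquad\|F-\pi\|_\rho\le o(1)\rho^4,\qquad|\pi|_\rho\le C\rho^4,
\end{equation}
uniformly in $j$. We stop as soon as $|\pi|_\rho>\rho^4$. For $j=0$, take $\pi=0$.

Suppose that \eqref{ind} holds and $|\pi|_\rho\le\rho^4$. Apply Proposition \ref{key} with $\eta=2\rho^4$, so that $\rho^J\le\eps\le2\rho$. By \eqref{compare}, $|G-\pi|_{\rho/4}\le C\rho^{k'}$. Lemma \ref{Taylor} gives a radial polynomial $\pi'$ and a non-radial polynomial $T$, of degree at most $4$, with
\[
|\pi'|_\rho+|T|_\rho\le C\rho^{k'},\qquad|G-\pi-\pi'-T|_{2\theta\rho}\le C\theta^{k''}\rho^{k'}.
\]
Let $\cB_{j+1}=\cB_j+T$. By Lemma \ref{update}, in the new coordinates
\[
[F-\pi-\pi']_{\theta\rho}\le C\theta^{k''}\rho^{k'}+C(\theta)\rho^{4+\kappa},\qquad\|F-\pi-\pi'\|_{\theta\rho}\le o(1)\rho^4.
\]
Choose $\theta$ with $C\theta^{k''}\le\frac12\theta^{k'}$, and then take $|t_*|$ small. Then \eqref{ind} holds at scale $\rho_{j+1}$ for $\pi+\pi'$.

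The coefficients of $T$ and $\pi'$ are $O(\rho_j^{k'-4})$, and $\sum_j\rho_j^{k'-4}=o(1)$. So the backgrounds remain in our family, $a_2=o(1)$, and $R_j(t_*)=I+o(1)$. The center moves by $O(\rho_j^{k'+\alpha})$ at each step, so $|\xi_j(t_*)|\le C|t_*|$. The process must stop, because \eqref{ind} and Proposition \ref{key}(1) give $\bA(t_*)\ge c/\rho_j$.

\emph{Step 2: the last scale.} Let $\rho$ be the last scale, and let $\xi(t_*)$ be the center of the last background. Take any sequence $t_*\to0$ and apply Proposition \ref{key} with $\eta=C\rho^4$. Since $|\pi|_\rho>\rho^4$ and $a_2\to0$, a subsequence has the limit $G_\infty=a+a'\pi_1\ne0$. The cylinder extends to both sides of $t_*$, so \eqref{sign} forces $a\ne0$. Hence
\[
\lambda^{-1}(\Sigma_{t_*}-\xi(t_*))\to\cM_a,\qquad\lambda^{1-\alpha}\approx\rho^4.
\]
By Proposition \ref{speed}, in $B_{\rho/2}$ we have
\[
|V|\le C\rho^2\lambda^\alpha\le C\lambda^{\frac{1+\alpha}2}.
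\]
The rest of $\Sigma_{t_*}\cap B_{r_0}$ is covered by the outer region and the annuli $\frac14\theta\rho_j\le r\le\frac12\rho_j$, where \eqref{outer} holds. Therefore $\lambda\bA(t_*)\to\max_{\cM_a}|A|$ and $\bH(t_*)\le C\bA(t_*)^{\frac{|\alpha|-1}2}$ along the subsequence. The sequence was arbitrary, so (2) follows.

Outside the tip, $\Sigma_{t_*}\cap B_{r_0}$ is a small graph over $\xi(t_*)+\cC$. By Remark \ref{topology}, the sign of $a$ is the same for all sequences. Each side of $\cC$ contains exactly one leaf with $\max|A|=1$. This proves (1).
\end{proof}

\section{$C^0$ and smooth estimates in Proposition \ref{key}}\label{C0}

We first show that Hausdorff convergence of blow-ups to a smooth hypersurface implies smooth convergence.

\begin{lem}\label{regular}
Rescale $\{\Sigma_t\}$ parabolically by factors tending to infinity, about points tending to $(O,0)$. Suppose that the rescaled flows are defined in $U\times(t_1,t_2]$ and accumulate there only on a fixed smooth hypersurface $M$. Suppose also that they separate the two sides of $M$ outside neighborhoods shrinking to $M$. Then they converge smoothly to $M$, with multiplicity one, on compact subsets of $U\times(t_1,t_2]$.
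\end{lem}

\begin{proof}
The density of $\cC$ is less than $2$. This follows from Crofton's formula, since a generic great circle meets $\Lambda$ at most four times and an open set of great circles misses it. By the monotonicity formula, the Gaussian density ratios of any limit integral Brakke flow are at most the density of $\cC$. So at almost every time the limit has multiplicity at most one on $M$.

The Gaussian density ratios of the rescaled flows at a small fixed scale are therefore at most slightly larger than $1$. White's local regularity theorem \cite{W} gives curvature bounds up to the time $t_2$. The limit has at most one sheet by the density bound, and at least one by separation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Rescale $Q_\rho$ to $Q_1$, keeping the letter $\rho$ for the original radius. Then $|F|\le\eps=\lambda^{1-\alpha}$, and the right side of \eqref{R} becomes $C\omega\rho^\delta r^{\delta-1}+C\rho^{J+1}r^J$. Under this and any further magnification about a point of the axis, the maps $\Psi_t$ subconverge to a time-independent rigid motion. The convergence is $C^1$, and it is smooth away from the axis.

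\emph{The intermediate region.} For $r\ge K\lambda$, \eqref{F} gives $|d|\le CK^{\alpha-1}r$ on $\Pi_t$. Rescale by $1/r$ and argue by contradiction using Lemma \ref{regular}. For large $K$, this shows that $\Pi_t$ is a graph in $Q_{15/16}\cap\{r\ge K\lambda/2\}$ with small scale-invariant derivatives. The graph function satisfies $|u|\le C\eps r^\alpha$. It solves a parabolic equation that the zero function solves up to the error $O(\rho^{J+1}r^J)$. Since $\eps\ge\rho^J$, Schauder estimates give (1).

\emph{The linear approximation.} By (1), \eqref{eqPi} and \eqref{R}, the bounded function $g=u/(\eps r^\alpha)$ satisfies
\[
|\partial_tg-\cD g|\le Cr^{-2}\left((\lambda/r)^{1-\alpha}+\rho^\delta r^\delta\right).
\]
Let $\bar G$ be the bounded solution of \eqref{heat} on $Q_{3/4}$ whose data on the parabolic boundary are those of $g$, cut off in $r\le2K\lambda$. It exists as a limit of solutions on annuli. Put $G=\eps\bar G$. Since $m_*\ge3$, we have $\cD r^{-1/2}\le-\frac14r^{-5/2}$ and $\cD r^\delta\ge\delta r^{\delta-2}$. The maximum principle on $\{2K\lambda\le r\le\frac34\}$ therefore gives
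\[
|g-\bar G|\le C\left((\lambda/r)^{1/2}+\rho^\delta(2-r^\delta)\right).
\]
Together with \eqref{F}, this yields
\begin{equation}\label{neck}
|F/\eps-\bar G|\le C\left((\lambda/r)^\kappa+\rho^\delta\right)\qquad\text{on }\Pi\cap Q_{2/3}.
\end{equation}
For $r\le3K\lambda$ this bound is trivial. Multiplying by $r$ proves the weighted estimate in (2).

\emph{The tip region.} Consider a sequence as in (3), and times $t$ of $Q_{1/2}$ with $\bar G(O,t)\to a$, where now $a=0$ is allowed. Magnify the flow $\Sigma$ by the further factor $1/\lambda$ about $(\xi(t),t)$, and rotate it by $R(t)^{-1}$. A subsequence of the tracks converges on $\{t\le0\}$ in the Hausdorff sense. The functions $\bar G$ are uniformly Lipschitz, so \eqref{neck} gives $|F-a|\le Cr^{-\kappa}$ on the limit. By Lemma \ref{Liouville}, $F=a$ there.

It follows that $F/\eps-\bar G\to0$ uniformly on $\Pi\cap Q_{1/2}\cap\{r\le K'\lambda\}$ for each fixed $K'$. With \eqref{neck}, this completes the proof of (2). If $a\ne0$, the leaf $\cM_a$ is smooth, and Lemma \ref{regular} gives (3).
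\end{proof}

\section{The velocity estimate in Proposition \ref{speed}}\label{velocity}

Interior estimates give only $|V|\le C\eta r^{\alpha-2}$. We gain the missing factor $(r/\rho)^2$ from a barrier for the equation satisfied by $V$.

\begin{proof}[Proof of Proposition \ref{speed}]
Rescale as in Section \ref{C0}. Let $\cM=\lambda\cM_a$ and $P=P_{\eps a}$, and note that $r\ge c\lambda$ on $\cM$. Let $I$ be a short interval about $t_1$. By parts (1) and (3) of Proposition \ref{key}, for $t\in I$ the hypersurface $\Pi_t$ is a normal graph over $\cM\cap B_{1/2}$. Its scale-invariant $C^3$ norm is at most $\min\{\omega,C(\lambda/r)^{1-\alpha}\}$. Here $\omega$ is as small as we wish if $I$ is short and we are far along the sequence.

Differentiate \eqref{eqPi} along the normal motion. The derivative of $H$ is $\Delta V+|A|^2V$. The derivatives of $y$, $\nu$ and $A$ are linear in $V$, $\nabla V$ and $\nabla^2V$. The only inhomogeneous term is $\partial_t\cR$, which is $O(\rho^\delta\eps r^{\alpha+\delta-2})$ by \eqref{R}. Transfer $V$ to $\cM$ by the graph map and put $f=V/(\eps P)$. Then
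\[
\mathcal Lf:=\partial_tf-\cD f-e_2\cdot\nabla^2f-\frac{e_1}{r}\cdot\nabla f-\frac{e_0}{r^2}f=O(\rho^\delta r^{\delta-2}),
\]
where $|e_j|\le C\omega^{1/2}(\lambda/r)^\varsigma+C\rho^\delta r^\delta$. By Proposition \ref{key}, we also have $|f|\le Cr^{-2}$.

For $C\lambda\le s\le\frac12$, let
\[
\Phi_s=C_0+(\lambda/\hat r)^\varsigma-(\hat r/s)^\delta,
\]
with $C_0$ chosen so that $1\le\Phi_s\le C$ on $\cM\cap B_s$. If $\omega$ and $\rho$ are small, Lemma \ref{radius} gives
\[
\mathcal L\Phi_s\ge c\,r^{-2}\left((\lambda/r)^\varsigma+(r/s)^\delta\right)\ge c's^{-2}\Phi_s\qquad\text{on }\cM\cap B_s.
\]
So both $\Phi_s$ and $e^{-c't/s^2}\Phi_s$ are positive supersolutions. For a constant $b$ we have
\[
|\mathcal L(f-b)|\le C(\omega^{1/2}+\rho^\delta)(1+|b|)\,\mathcal L\Phi_s.
\]
For $t'<t$ in $I$, the maximum principle therefore yields
\begin{multline}\label{forget}
\sup_{B_s}|f-b|(t)\le C\sup_{\partial B_s\times[t',t]}|f-b|+Ce^{-c'(t-t')/s^2}\sup_{B_s}|f-b|(t')\\
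+C(\omega^{1/2}+\rho^\delta)(1+|b|).
\end{multline}

First take $b=0$ and use $|f|\le Cr^{-2}$. For suitable large constants $M$ and $M'$, \eqref{forget} on $B_{2s}$ shows the following: if $|f|\le Ms^{-2}$ in $B_s$ for $t\ge t'$, then $|f|\le M(2s)^{-2}$ in $B_{2s}$ for $t\ge t'+M's^2$. Start with $s=C\lambda$ at the left endpoint of $I$, and double $s$ until it reaches a small fixed size. The waiting times form a geometric series whose sum is less than $|I|/4$. So $|f|\le C$ in $B_{1/2}$ on a fixed interval about $t_1$. This is the first assertion.

Next take $b=\partial_tG_\infty(O,t_1)$, $t=t_1$ and $t'=t_1-s$. Along the sequence, $f\to\partial_tG_\infty$ on $\partial B_s$, and $\partial_tG_\infty$ is continuous at the axis by Lemma \ref{Taylor}. Pass to the limit in \eqref{forget}, and then let $s\to0$. We may let $\omega\to0$ as well, because $[t',t]$ shrinks to $t_1$. Thus $f\to b$ in the tip region. Since
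\[
\eps P(\lambda z)=\frac{\lambda\,z\cdot\nu}{(1-\alpha)a},
\]
this is the second assertion.
\end{proof}

\section{Singularities of infinite order}\label{last}

\begin{proof}[Proof of Theorem \ref{closed}]
Use the trivial background. The polynomial in Lemma \ref{leading} is invariant, so it is radial. Hence either $\|F-a\pi_\ell\|_\rho=o(\rho^{2\ell})$ with $a\ne0$, or $\ell=\infty$ and $\|F\|_\rho=O(\rho^k)$ for all $k$. The function $\pi_j(\cdot,-1)$ is a Laguerre polynomial in $r^2/4$ and has $j$ simple positive zeros.

Let $N_0$ be the intersection number in the statement. It is finite because $\Sigma_{t_1}$ is analytic and compact, and does not contain $O$. Choose an integer $l>\max\{N_0,1\}$ with $l\ne\ell$. Let $\Sigma'_t$ be the invariant flow of \cite{V,L} with parameter $l$, as described in the introduction. Its tip has size comparable to $(-t)^{l/(1-\alpha)}$, so its order is $l$.

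Dilate $\Sigma'$ parabolically by a large factor. Then $\Sigma'_{t_1}$ is smoothly close to $\cC$ on an annulus containing $\Sigma_{t_1}$, so the two profile curves meet at most $N_0$ times. By the Sturmian theorem, the number of intersections does not increase in time; see \cite{A} away from the axes and \cite{CP} at the axes.

As $t\nearrow0$, the difference of the two graph functions at scale $\sqrt{-t}$ converges, after normalization, to a nonzero multiple of $r^\alpha\pi_{\min\{l,\ell\}}(\cdot,-1)$. So $\min\{l,\ell\}\le N_0$, and hence $\ell\le N_0$.
\end{proof}

To prove Theorem \ref{example}, we prescribe the size of the tip and solve outwards from the axis, as in Tychonoff's example for the heat equation.

\begin{proof}[Proof of Theorem \ref{example}]
Write $x=|x'|$. The hypersurfaces $|x''|=u(x,t)$ move by mean curvature if
\begin{equation}\label{profile}
u_t=\frac{u_{xx}}{1+u_x^2}+\frac px\,u_x-\frac qu.
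\end{equation}
The cone is $u=c_0x$, where $c_0=\sqrt{q/p}$. We prescribe
\[
u(0,t)=\lambda(t):=e^{1/t},\qquad u_x(0,t)=0.
\]

\emph{Step 1: the stationary solution.} Let $\psi(z)$ be the stationary solution with $\psi(0)=1$ and $\psi'(0)=0$. In the variable $s=\log z$, the pair $(X_1,X_2)=(\psi/z,\psi')$ solves
\begin{equation}\label{ODE}
\dot X_1=X_2-X_1,\qquad\dot X_2=(1+X_2^2)(q/X_1-pX_2).
\end{equation}
It starts in the open positive quadrant. Every square $[c_0/K,c_0K]^2$ with $K>1$ is forward invariant, and its boundary contains no orbit. So $\psi$ is global and $(X_1,X_2)\to(c_0,c_0)$.

The linearization $\mathbf M$ at this point has trace $-m$ and determinant $2(m-1)$, so it is stable. Choose a Hermitian norm on $\mathbb C^2$ and a small $c>0$ such that
\[
\operatorname{Re}\langle e^{i\vartheta}\mathbf MY,Y\rangle\le-2c|Y|^2\qquad\text{for }|\vartheta|\le c.
\]

\emph{Step 2: the method.} Fix $t_*=-1/N$ with $N$ large, and define $\tau$ by $1/t=-N(1+\tau)$. Then $\lambda=e^{-N(1+\tau)}$ and $\partial_t=N(1+\tau)^2\partial_\tau$. We use the Cauchy--Kovalevskaya method with a shrinking radius (compare \cite{N}).

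For $Y=\sum Y_j\tau^j$, put $\|Y\|_\varrho=\sum|Y_j|\varrho^j$. This norm is submultiplicative on scalar series, and $\partial_\varrho\|Y\|_\varrho=\|Y_\tau\|_\varrho$. Each system below has the form $Y'=\mathcal F+\mathcal G\,Y_\tau$, with $\mathcal F$ and $\mathcal G$ holomorphic in $(\tau,Y)$ for small $Y$. Truncating all series in $\tau$ at a fixed degree turns it into an ODE. If $\varrho$ decreases at the speed $C\|\mathcal G\|_\varrho$, the term containing $Y_\tau$ is absorbed in the derivative of $\|Y\|_\varrho$. The resulting bounds do not depend on the truncation. By Montel's and Ascoli's theorems, they give a solution that is holomorphic in $\tau$ and satisfies the same bounds.

We start with $\varrho=4\theta$, where $\theta$ is small and will be fixed in Step 5. The constants $c$ and $C$ below do not depend on $\theta$ or $N$.

\emph{Step 3: the tip region.} Write $u=\lambda U(z,\tau)$ with $z=x/\lambda$, and put $W=U_z/\sqrt{1+U_z^2}$ and $\beta=N(1+\tau)^2\lambda^2$. Then \eqref{profile} becomes
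\[
U_z=\frac{W}{\sqrt{1-W^2}},\qquad W_z+\frac pzW=\sqrt{1-W^2}\left(\frac qU+\beta\bigl(U_\tau-N(U-zU_z)\bigr)\right),
\]
with $(U,W)=(1,0)$ at $z=0$. We have $\|\beta\|_{4\theta}\le2Ne^{-2N(1-4\theta)}$. The truncated system has a holomorphic solution near $z=0$, by Picard iteration with the integrating factor $z^p$.

Fix a large $z_0$ and a thin convex complex neighborhood of $[0,z_0]$. Let $Y$ be the difference between $(U,W)$ and its value for $\psi$. Along rays from $0$, the term $pW/z$ has a favorable sign. Using the Euclidean norm on $\mathbb C^2$, we get $\|Y\|_\varrho'\le C\|Y\|_\varrho+Ce^{-N}$ with $\varrho'=-Ce^{-N}$. So the solution exists on this neighborhood, and $\|Y\|_\varrho\le Ce^{-N}$.

\emph{Step 4: the intermediate region.} Now let $Y=(U/z-c_0,\,U_z-c_0)$ and $s=\log z$. The system is \eqref{ODE}, with the term
\[
\beta z^2(1+U_z^2)\bigl(\partial_\tau Y_1-N(Y_1-Y_2)\bigr)
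\]
added to the second equation. Solve it along the rays $s=\log z_0+\zeta e^{i\vartheta}$, with $\zeta\ge0$ and $|\vartheta|\le c$, as long as $\operatorname{Re}s\le(1-5\theta)N$. There $\|\beta z^2\|_{4\theta}\le2Ne^{-2\theta N}$.

If $z_0$ and then $N$ are large, $Y$ is initially small. In the norm of Step 1 we obtain $\|Y\|_\varrho'\le-c\|Y\|_\varrho$ with $\varrho'=-CNe^{-2\theta N}$. So $Y$ is holomorphic for $s$ in this truncated sector and $|\tau|<3\theta$, and $|Y|\le e^{-c\zeta}$.

\emph{Step 5: the outer region.} At $x_1=e^{-8\theta N}$ we have $s=N(1-8\theta+\tau)$. If $\theta$ is small, this lies in the truncated sector for all $|\tau|<3\theta$. Put $h=u-c_0x$ and
\[
\mathcal E(x)=(N+1/x)\|h\|_\varrho+\|h_x\|_\varrho.
\]
With $\varrho=2\theta$, Cauchy's estimates give $\mathcal E(x_1)\le Ce^{-cN/2}$. For $x\ge x_1$ we solve
\[
h_{xx}=(1+u_x^2)\left(N(1+\tau)^2h_\tau+\frac qu-\frac px\,u_x\right).
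\]
While $\mathcal E$ is small, the last two terms together have norm at most $C\mathcal E/x$. Because of the weight $N$ in $\mathcal E$, the term containing $h_\tau$ is absorbed by $\varrho'=-C$. Thus $\mathcal E'\le(N+C/x)\mathcal E$. For $x_1\le x\le x_2:=\theta/C$, we get $\varrho\ge\theta$ and
\[
\mathcal E\le C\exp\left(N\left(-\tfrac c2+8C\theta+\theta\right)\right)\le Ce^{-cN/4},
\]
once $\theta$ is fixed small enough. The radius $x_2$ does not depend on $N$.

\emph{Step 6: conclusion.} For every $t_*$ close to $0$ we have found a smooth real solution on $0\le x<x_2$, for $t$ near $t_*$. Its Taylor series at $x=0$ is even and is determined by $\lambda(t)$ through \eqref{profile}. Time slices of a smooth mean curvature flow are analytic. So the solutions for different $t_*$ agree on overlaps, and they define a properly embedded flow in $B_{x_2}$ on some interval $[t_0,0)$.

Evaluate the estimates at $\tau=0$, where $N=1/|t|$. They give $u\approx\lambda+x$ and $|u_x|\le Cx/(\lambda+x)$. For $x\le x_1$,
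\[
|u_t|=N\lambda\,|U_\tau-N(U-zU_z)|\le CN^2x_1,\qquad|u-c_0x|\le Cx_1.
\]
For $x\ge x_1$, both quantities are at most $C(\theta)e^{-cN/4}$. So $|H|$ and $|u-c_0x|$ are at most $e^{-c'/|t|}$ for some $c'>0$. In particular, the tangent flow is $\cC$ with multiplicity one. Finally, \eqref{profile} gives $|A|\le C/(\lambda+x)$, while $|A|\ge1/\lambda$ at $x=0$.
\end{proof}

\end{document}
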